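\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\baselinestretch}{1.1}
\newtheorem{lem}{Lemma}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{comm}{Comments}
\def\proof{\noindent{\bf Proof. }}
\def\qed{~$\Box$\medskip}
\def\K{{\sf K}}
\def\eps{\varepsilon}
\def\te{\widetilde\eta}
\def\tp{\widetilde\pi}
\def\vt{\vartheta}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
\Large\bf Asymptotics of quarter plane loops with weighted corners,
and of permutations sortable by two parallel stacks or by a deque
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A quarter plane loop is a walk in $\mathbb N^2$ with unit steps that starts and ends at the origin. A corner is a factor North--West or East--South. We give each corner a real weight $a$, possibly negative, and trade it for a weight on the peaks of the loop. This leads to the growth rate of the weighted number of loops for every $a$, and to an asymptotic equivalent for every $a\neq-1/2$. Two conjectures of Albert and Bousquet-M\'elou follow. The main application is the asymptotic solution of a counting problem that goes back to Knuth. The numbers of permutations of size $n$ sortable by two parallel stacks and by a deque are equivalent to $\kappa\mu^nn^{-\gamma}$ and $\kappa'\mu^nn^{-3/2}$, as conjectured by Elvey Price and Guttmann. The constants $\mu\approx8.2814$ and $\gamma\approx2.4733$ are expressed in terms of the root of one explicit equation.
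\end{abstract}

\section{Introduction}

Write $\mathbb N=\{0,1,2,\dots\}$, and let ${\sf E},{\sf N},{\sf W},{\sf S}$ be the four unit steps of the square lattice. For $n\in\mathbb N$, let ${\cal L}_n$ be the set of \emph{loops} with $2n$ steps, that is, of walks from $(0,0)$ to $(0,0)$ that stay in $\mathbb N^2$. The \emph{height} of a point is the sum of its coordinates. Along a loop, the height describes a Bernoulli excursion.

A \emph{peak} of a loop $w$ is a local maximum of the height, in other words a factor ${\sf EW}$, ${\sf NS}$, ${\sf NW}$ or ${\sf ES}$. The peaks of the last two kinds are called \emph{corners}. Let ${\rm pk}(w)$ and ${\rm co}(w)$ be the numbers of peaks and of corners, and set
\[Q_n(a)=\sum_{w\in{\cal L}_n}a^{{\rm co}(w)},\qquad Q(a,u)=\sum_{n\geq0}Q_n(a)u^n=1+2u+(8+2a)u^2+\cdots,\]
\[\Phi(\sigma,p)=\frac1{1-p}\sum_{n\geq0}\Big(\frac{\sigma}{1-p}\Big)^{2n}\sum_{w\in{\cal L}_n}p^{{\rm pk}(w)}.\]
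These two series carry the same information.

\begin{pro}\label{trade}
Let $a\neq1$. For $s$ small enough,
\begin{equation}\label{change}
Q(a,s^2)=(1-a)\,\Phi(\sigma,p),\qquad\text{where }\ \sigma=(1-a)s,\quad p=a+2\sigma^2.
\end{equation}
\end{pro}

For $a\in\mathbb R$, define $\rho(a)>0$ and $\theta(a)\in(0,\pi]$ by
\[\begin{array}{lll}
\displaystyle\rho(a)=\frac1{(2+\sqrt{2+2a})^2},\quad&\displaystyle\cos\theta(a)=1-\sqrt{\frac2{1+a}}\quad&\text{if }a\geq-1/2,\\[4mm]
\displaystyle\rho(a)=\frac{-a}{2(1-a)^2},&\displaystyle\cos\theta(a)=1+\frac1a&\text{if }a\leq-1/2.
\end{array}\]
Our first result is the following.

\begin{theo}\label{loops}
For any real $a$, the series $Q(a,\cdot)$ has radius of convergence $\rho(a)$. If $a\neq-1/2$, there exists $\kappa(a)>0$ such that
\[Q_n(a)\sim\kappa(a)\,\rho(a)^{-n}\,n^{-1-\pi/\theta(a)},\]
and in particular the series $\partial_uQ(a,u)$ converges at $u=\rho(a)$.
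\end{theo}

The series $Q$ was introduced by Albert \& Bousquet-M\'elou \cite{ABM}, who made three conjectures about it: its radius is $\rho(a)$ for $a\geq-1$; its derivative converges at the radius for $a\geq-1/3$; and $Q_n$ has non-negative coefficients as a polynomial in $a+1$. Theorem \ref{loops} proves the first two. We do not prove the third, and we will not need it. The exponent on the branch $a>-1/2$ was conjectured in Elvey Price \& Guttmann \cite{EPG}.

The values of $a$ that matter for permutations are negative, so that the weights do not define a random walk. The way around this is Proposition \ref{trade}. A heuristic for the exponent then comes from Labarbe \& Marckert \cite{LM}. They cut a Bernoulli trajectory into its ascending and descending runs, and show that prescribing the number of peaks only changes the scale of the Brownian limit: if a proportion $r$ of the steps belong to a peak, the trajectory is stretched by the factor $\sqrt{(1-r)/r}$. Now, for $a>-1/2$ and $s^2=\rho(a)$, the weight of a peak in \eqref{change} is $p=(\sqrt{2+2a}-1)^2$. It is \emph{positive}, even when $a$ is not. It corresponds to $r=\sqrt p/(1+\sqrt p)$, hence to a stretching of the height by $p^{-1/4}$, while the difference of the two coordinates is not affected. Once this stretching is undone, the quarter plane becomes a cone whose angle $\theta$ satisfies $\tan(\theta/2)=p^{-1/4}$. This angle is $\theta(a)$, and $1+\pi/\theta$ is the exponent found by Denisov \& Wachtel \cite{DW} for random walks in such a cone.

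This argument only explains the statement. The proofs use an operator factorization, which can be read as a decomposition into runs, and then an exact computation of $\Phi$.

\subsubsection*{Consequences in terms of two parallel stacks}

A permutation is \emph{sortable} by a storage device if its entries, read from left to right, can be put in the device and taken out so that they leave in increasing order. Knuth \cite[Section 2.2.1]{KNU} found the Catalan numbers for one stack, and asked for the number of permutations obtained with a deque (a list with insertions and deletions at both ends). The companion problem for two stacks in parallel originates in Even \& Itai \cite{EI}, Tarjan \cite{TAR} and Pratt \cite{PRA}. Let $s_n$ be the number of permutations of size $n$ sortable by two parallel stacks, and
\[S(t)=\sum_{n\geq0}s_nt^n=1+t+2t^2+6t^3+23t^4+\cdots.\]

\begin{pro}[Albert \& Bousquet-M\'elou \cite{ABM}]\label{abm}
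The series $S=S(t)$ satisfies
\begin{equation}\label{abm1}
Q\Big(\frac1S-1,\ \frac{tS^2}{(2S-1)^2}\Big)=2S-1.
\end{equation}
Moreover, there are non-negative integers $c_{n,k}$, with $c_{1,0}=1$, such that
\begin{equation}\label{abm2}
S=1+\sum_{n\geq1}\sum_{k=0}^{2n}c_{n,k}\Big(1-\frac1S\Big)^k(tS^2)^n.
\end{equation}
\end{pro}
In the terminology of \cite{ABM}, $c_{n,k}$ counts the connected standard arch systems with $n$ arches and $k$ left-right pairs.

We say that a function is \emph{$\Delta$-analytic at $r>0$} if it is holomorphic in a domain of the form $\{|t|<r',\ t\neq r,\ |\arg(1-t/r)|<\varphi\}$, with $r'>r$ and $\varphi>\pi/2$. For $\theta\in(\pi/2,\pi)$, set
\begin{equation}\label{phic}
\Phi_c(\theta)=1-4\tan\theta\,\cot^2\frac\theta2\int_0^\infty\frac{\xi^2\tanh(\theta\xi/2)}{\sinh\pi\xi}\,d\xi.
\end{equation}
Here is our main result.

\begin{theo}\label{stacks}
The equation $\Phi_c(\theta)=2\sin^4(\theta/2)$ has a unique solution $\theta_*$ in $(\pi/2,\pi)$. Set
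\[\mu=\Big(1-\frac1{\cos\theta_*}\Big)^2,\qquad\gamma=1+\frac\pi{\theta_*}.\]
There exists $\kappa>0$ such that
\[s_n\sim\kappa\,\mu^n\,n^{-\gamma}.\]
Moreover $S$ is $\Delta$-analytic at $1/\mu$, and there exists $e_1>0$ such that, when $t\to1/\mu$ in the corresponding domain,
\begin{equation}\label{trans}
2(1-\sqrt t)^2-\frac1{S(t)}\sim e_1(1-\mu t).
\end{equation}
\end{theo}

Numerically, $\theta_*\approx2.1324$, $\mu\approx8.2814$ and $\gamma\approx2.4733$. These values agree with the estimates on which Elvey Price \& Guttmann \cite{EPG} based their conjecture for $s_n$. Albert \& Bousquet-M\'elou had shown, assuming their conjectures on $Q$, that the left hand side of \eqref{trans} vanishes at the radius of $S$.

\subsubsection*{Consequences in terms of deques}

Let $d_n$ be the number of permutation of size $n$ sortable by a deque, and $D(t)=\sum_{n\geq0}d_nt^n$.

\begin{pro}[Elvey Price \& Guttmann \cite{EPG}]\label{epg}
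With $S=S(t)$,
\[D(t)=1+\frac t2\Big(1+2(1-t)S-\sqrt{E(t)}\Big),\qquad E(t)=\big(1+2(1-t)S\big)^2-8S.\]
\end{pro}

\begin{cor}\label{deque}
There exists $\kappa'>0$ such that $d_n\sim\kappa'\mu^nn^{-3/2}$.
\end{cor}

This was also con\-jec\-tured in \cite{EPG}. To our knowledge, the best unconditional results on $s_n$ and $d_n$ were the equality of their growth rates, due to Elvey Price \cite{EP}, and the bounds of Albert, Atkinson \& Linton \cite{AAL}, which place this rate between $7.89$ and $8.35$.\medskip

\proof Set $\sigma_*=\mu^{-1/2}$ and $\eps(\sigma)=2(1-\sigma)^2-1/S(\sigma^2)$. By expanding, one checks that
\[E(\sigma^2)=S(\sigma^2)^2\,\eps(\sigma)\,\eps(-\sigma).\]
A direct sum of permutations is sortable if and only if each summand is. Hence $R=1-1/S$ counts the sum-indecomposable sortable permutations, and its $n$th coefficient lies in $[0,s_n]$. Since $\gamma>2$, the series $S$, $R$ and $R'$ converge for $|t|\leq1/\mu$, and $S$ does not vanish there because $S(1-R)=1$.

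We have $\eps(\sigma)=\psi(\sigma)-4\sigma$, where $\psi(\sigma)=1+2\sigma^2+R(\sigma^2)$ has non-negative coefficients. By \eqref{trans}, $\eps(\sigma_*)=0$ and $\psi'(\sigma_*)<4$. Thus $|\psi'|<4$ on the disc $|\sigma|\leq\sigma_*$, and $\eps$ is injective on this disc. It follows that $1/\mu$ is the only zero of $E$ in $|t|\leq1/\mu$. Moreover, by \eqref{trans}, $E(t)$ is equivalent to a positive multiple of $1-\mu t$ near this point. Therefore $D$ is $\Delta$-analytic at $1/\mu$, and $D(t)=D(1/\mu)-(c+o(1))\sqrt{1-\mu t}$ for some $c>0$. We conclude with the transfer theorem (Proposition \ref{FO} below).\qed

\section{Combinatorial facts: from corners to peaks}

Let ${\cal H}$ be the Hilbert space of series $\phi(x,y)=\sum_{k,l\geq0}\phi_{k,l}x^ky^l$ with square summable coefficients. They define holomorphic functions for $|x|,|y|<1$. The monomial $x^ky^l$ stands for the point $(k,l)$, and we write ${\bf 1}$ for the constant series, which stands for the origin.

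Let $J$ be the multiplication by $x+y$. It appends a step ${\sf E}$ or ${\sf N}$, and $\|J\|\leq2$. Its adjoint $J^*$ appends a step ${\sf W}$ or ${\sf S}$, and discards the walks that leave $\mathbb N^2$. Hence $J^*J$ appends a peak. The peaks ${\sf EW}$ and ${\sf NS}$ are always allowed and do not move the endpoint, so that the self-adjoint operators
\[A=J+J^*,\qquad B=J^*J-2\]
append respectively a step and a corner.

\subsection{Proof of Proposition \ref{trade}}

Two corners never share a step. Writing $a=1+(a-1)$, we may then count the loops in which some corners are marked, a marked corner being a single move of weight $(a-1)s^2$. For small $s$, this gives
\begin{equation}\label{Qop}
Q(a,s^2)=\big\langle(1-sA-(a-1)s^2B)^{-1}{\bf 1},{\bf 1}\big\rangle.
\end{equation}
The same argument applies to peaks, with $J^*J$ in place of $B$. Multiplying the operator by $1-p$, we obtain, for $p\neq1$ and small $\sigma$,
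\begin{equation}\label{Phiop}
\Phi(\sigma,p)=\langle\K^{-1}{\bf 1},{\bf 1}\rangle,\qquad\K=1-p-\sigma A+\sigma^2J^*J=(1-\sigma J^*)(1-\sigma J)-p.
\end{equation}
For the values of $\sigma$ and $p$ given in \eqref{change}, we have $\K=(1-a)(1-sA-(a-1)s^2B)$.\qed

The factorization in \eqref{Phiop} is the decomposition into runs: $(1-\sigma J)^{-1}$ appends an ascending run and $(1-\sigma J^*)^{-1}$ a descending one, both possibly empty. From now on, $\Phi$ is defined by \eqref{Phiop} on the whole open set where $\K$ is invertible. It is holomorphic there.

\begin{lem}\label{def}
Let $\sigma$ and $p$ be real.\\
$(i)$ If $p<0$, or if $0\leq\sigma<1/2$ and $p<(1-2\sigma)^2$, then $\K$ is invertible, $\Phi>0$ and $\partial_p\Phi>0$.\\
$(ii)$ If $\sigma<0$ and $p>(1-2\sigma)^2$, then $\K$ is invertible.
\end{lem}
\proof We have $\langle\K\phi,\phi\rangle=\|(1-\sigma J)\phi\|^2-p\|\phi\|^2$ and $\|J\|\leq2$. Hence $\K$ in case $(i)$, and $-\K$ in case $(ii)$, is bounded below by a positive constant. Finally $\partial_p\Phi=\|\K^{-1}{\bf 1}\|^2$.\qed

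\subsection{A domain without singularities}

\begin{lem}\label{disc}
For any real $a$, the series $Q(a,\cdot)$ extends holomorphically to a neighborhood of $\{|u|\leq\rho(a),\ u\neq\rho(a)\}$.
\end{lem}
\proof Let $\phi$ be a unit vector and $v=\|J\phi\|$. Then $|\langle A\phi,\phi\rangle|\leq2v$ and $\langle B\phi,\phi\rangle=v^2-2$. Set $\lambda=1/s$. The numerical range of $\lambda^2-\lambda A-(a-1)B$ is thus contained in the compact set of values of
\[\chi(\lambda)=\lambda^2-w\lambda-(a-1)(v^2-2),\qquad0\leq v\leq2,\quad-2v\leq w\leq2v.\]
An operator whose numerical range is at positive distance from $0$ is invertible. Set $\lambda_0=\rho(a)^{-1/2}$. By \eqref{Qop}, it suffices to show that $\chi$ has no root with $|\lambda|\geq\lambda_0$, except possibly $\pm\lambda_0$.

The definition of $\rho$ gives $\lambda_0>2$ and $\lambda_0^2>2|a-1|$. A non-real root satisfies $|\lambda|^2=|a-1|\,|v^2-2|<\lambda_0^2$. For a real $\lambda$ with $|\lambda|>\lambda_0$, we have
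\[\chi(\lambda)>\lambda_0^2-2v\lambda_0-(a-1)(v^2-2)=
\begin{cases}(2-v)\big(2\lambda_0+(a-1)(2+v)\big)&\text{if }a\geq-1/2,\\[1mm]
(1-a)\big(v-\frac{\lambda_0}{1-a}\big)^2&\text{if }a\leq-1/2.\end{cases}\]
Both expressions are non-negative (for the first one, use $\lambda_0\geq3$).\qed

\section{Computation of the generating function of peaks}

We follow the method of Fayolle, Iasnogorodski \& Malyshev \cite{FIM}, in which a functional equation is lifted to an elliptic curve. It was applied to counting problems by Raschel \cite{RAS}. Theta functions and their modular transformation are used to derive asymptotics in Elvey Price, Nessmann \& Raschel \cite{ENR}. Here the factorization \eqref{Phiop} makes the computation short, and we give it in full.

\subsection{Parametrization}

Let $\eta\in(0,\pi)$, $L>0$ and $j\in\{0,1\}$, with $\eta\neq\pi/2$ if $j=0$. The index $j=0$ will serve for $a>-1/2$, and $j=1$ for $a<-1/2$. Let $\vt_1,\dots,\vt_4$ be the Jacobi theta functions with nome $e^{-L}$, and set $T=\vt_1/\vt_2$, $T_1=\vt_1/\vt_3$, $T_2=\vt_4/\vt_2$. The half-period formulas \cite[Chapter XXI]{WW} give
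\[T(z+\tfrac\pi2)=-\frac1{T(z)},\qquad T_1(z+\tfrac\pi2)=\frac1{T_2(z)},\qquad T_2(z+\tfrac\pi2)=-\frac1{T_1(z)},\]
\[T(z+iL)=-T(z),\qquad T_1(z+\tfrac{iL}2)=iT_2(z),\qquad T_2(z+\tfrac{iL}2)=iT_1(z).\]
Define
\[x(\omega)=T\Big(\frac\omega2\Big)T\Big(\frac{\eta-\omega}2\Big)\ \text{ if }j=0,\qquad x(\omega)=T_1\Big(\frac\omega2\Big)T_2\Big(\frac{\eta-\omega}2\Big)\ \text{ if }j=1,\]
and set $\te=\eta+ijL$, $\tp=\pi+ijL$. In both cases, $x$ is real on the real axis and elliptic, with periods $2\pi$ and $2iL$. Modulo the periods, its zeros are $0$ and $\te$, its poles are $\tp$ and $\tp+\te$, they are all simple, and
\begin{equation}\label{sym}
x(\te-\omega)=x(\omega),\qquad x(\omega+\tp)=1/x(\omega).
\end{equation}
We set $y(\omega)=x(-\omega)$, and we define three real numbers $\sigma\neq0$, $p$ and $m\neq0$ by
\begin{equation}\label{par}
\sigma=x(\pi-\eta),\qquad1-p=\sigma\lim_{\omega\to0}\Big(\frac1{x(\omega)}+\frac1{y(\omega)}\Big),\qquad m=x'(0).
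\end{equation}
By \eqref{sym}, $y(\te)=1/\sigma$ and $x'(\te)=-m$. Let
\[K(x,y)=\big(1-\sigma(x+y)\big)\big(1-\sigma(x^{-1}+y^{-1})\big)-p.\]

\begin{lem}\label{curve}
We have $K(x(\omega),y(\omega))=0$ identically, and $|x(\omega)|<1$ in the strip $\Sigma=\{|\re\omega-\eta/2|<\pi/2\}$.
\end{lem}
\proof The elliptic function $e(\omega)=1-\sigma(x(\omega)+y(\omega))$ has at most simple poles, located at $\tp$ and $\tp\pm\te$. It is even about $\tp$, and so it is regular at that point. It vanishes at $\pm\te$. Hence $e(\omega)e(\omega+\tp)$ has no pole, and is constant. By \eqref{sym} this product is $K(x(\omega),y(\omega))+p$, and its value at $\omega=0$ is $p$.

On the boundary of $\Sigma$ we have $\bar\omega\equiv\te-\omega+\tp$ modulo the periods. Then $\overline{x(\omega)}=x(\bar\omega)=1/x(\omega)$, that is, $|x|=1$. The function $x$ is $2iL$-periodic and has no pole in $\Sigma$, so that the maximum principle applies.\qed

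The singularities of $\Phi$ correspond to $L\to+\infty$. We set
\[q=e^{-2L},\quad\eps=(1-2\sigma)^2-p\quad\text{if }j=0,\qquad\qquad q=e^{-L},\quad\eps=-p\quad\text{if }j=1.\]

\begin{lem}\label{coord}
Let $\theta\in(0,\pi)$, with $\theta\neq\pi/2$ if $j=0$. Then $\sigma$, $\eps$ and $m$ extend to holomorphic functions of $(\eta,q)$ near $(\theta,0)$, and with $c=\cos\eta$,
\[\begin{array}{llll}
j=0:&\displaystyle\sigma=\frac{-c}{1-c}+O(q),&\displaystyle m=\frac{\tan(\eta/2)}2+O(q),&\eps=32\,\sigma(1+c)^2q+O(q^2),\\[4mm]
j=1:&\displaystyle\sigma=\frac1{2\sin(\eta/2)}+O(q),&\displaystyle m=\frac1{2\cos(\eta/2)}+O(q),&\eps=4(1+c)^2q+O(q^2).
\end{array}\]
In particular, $(\eta,q)\mapsto(\sigma,\eps)$ is biholomorphic near $(\theta,0)$, and $\K$ is invertible when $\eta$ is real and close to $\theta$, and $q>0$ is small.
\end{lem}
\proof The product formulas for the theta functions show the holomorphy, and give
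\[x(\omega)=x_0(\omega)\Big(1-2^{2-j}q\big(\cos\omega+\cos(\eta-\omega)\big)+O(q^2)\Big),\]
where $x_0(\omega)=\tan\frac\omega2\tan\frac{\eta-\omega}2$ if $j=0$, and $x_0(\omega)=\sin\frac\omega2/\cos\frac{\eta-\omega}2$ if $j=1$. This yields $m$, and
\[\sigma=x_0(\pi-\eta)\big(1+2^{2-j}q(1+c)(2c-1)+O(q^2)\big).\]
Up to $O(q^2)$, the constant term of the Laurent expansion of $1/x$ at $0$ is
\[\frac2{1-c}\big(1+4q(1+c)(2-c)\big)\ \text{ if }j=0,\qquad\sin\frac\eta2\,\big(1+6q(1+c)\big)\ \text{ if }j=1.\]
By \eqref{par}, $1-p$ is $2\sigma$ times this term. The expansions of $\eps$ follow (for $j=0$, write $\eps=1-p-4\sigma(1-\sigma)$). At $(\theta,0)$ we have $\partial_\eta\eps=0$, $\partial_\eta\sigma\neq0$ and $\partial_q\eps\neq0$, so the Jacobian does not vanish. The last assertion follows from Lemma \ref{def}.\qed

\subsection{An exact formula}

\begin{pro}\label{exact}
Let $\sigma,p,m$ be given by \eqref{par}, and set $\xi_k=k\pi/L$. If $\K$ is invertible, then
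\begin{equation}\label{formula}
\sigma\,\Phi(\sigma,p)=\frac\pi{2Lm^3}\sum_{k\geq1}(-1)^{jk}\,\xi_k\tanh\Big(\frac{\te\xi_k}2\Big)\,\frac{\xi_k+2\sigma m\sinh\te\xi_k}{\sinh\pi\xi_k}.
\end{equation}
\end{pro}
\proof Let $\phi=\K^{-1}{\bf 1}$. This series is symmetric in $x$ and $y$. The operator $\K$ multiplies by $K(x,y)$ and then removes the monomials with a negative exponent. The coefficient of $y^{-1}$ in $K$ is $-\sigma(1-\sigma x)$. Hence, for $|x|,|y|<1$,
\[xyK(x,y)\phi(x,y)=xy-F(x)-F(y),\qquad\text{where }F(x)=\sigma x(1-\sigma x)\phi(x,0).\]
By Lemma \ref{curve}, $f(\omega)=F(x(\omega))$ is holomorphic and $2iL$-periodic in $\Sigma$, a strip which contains the imaginary axis. Setting $g(\omega)=x(\omega)y(\omega)$, we have
\[f(\omega)+f(-\omega)=g(\omega)\ \text{ on }i\mathbb R,\qquad f(\te-\omega)=f(\omega)\ \text{ on }\Sigma,\qquad f'(0)=m\,\sigma\,\Phi(\sigma,p).\]
Write $f=\sum_{k\in\mathbb Z}f_ke^{\xi_k\omega}$ in $\Sigma$, and $g=\sum_{k\in\mathbb Z}g_ke^{\xi_k\omega}$ on $i\mathbb R$. The first two relations read $f_k+f_{-k}=g_k$ and $f_{-k}=e^{\te\xi_k}f_k$. Therefore
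\begin{equation}\label{fprime}
f'(0)=\sum_{k\geq1}\xi_k(f_k-f_{-k})=-\sum_{k\geq1}\xi_k\,g_k\tanh(\te\xi_k/2).
\end{equation}

It remains to compute $g_k$. The function $g$ is even, with a double zero at $0$, where $g\sim-m^2\omega^2$, and simple zeros at $\pm\te$, where $g'=\mp m/\sigma$. Since $g(\omega+\tp)=1/g(\omega)$, its poles are $\tp$ and $\tp\pm\te$, and the residues of $g(\omega)e^{-\xi_k\omega}$ at these three points add up to
\[e^{-\xi_k\tp}\Big(\frac{\xi_k}{m^2}+\frac{2\sigma}m\sinh\te\xi_k\Big).\]
Integrate $g(\omega)e^{-\xi_k\omega}$ around a period rectangle whose vertical sides are on $\re\omega=0$ and $\re\omega=2\pi$. The horizontal sides cancel, and the vertical ones give $2iL(e^{-2\pi\xi_k}-1)g_k$. As $e^{-\xi_k\tp}=(-1)^{jk}e^{-\pi\xi_k}$, we obtain
\[g_k=-(-1)^{jk}\,\frac\pi{2L}\ \frac{\xi_k+2\sigma m\sinh\te\xi_k}{m^2\sinh\pi\xi_k},\]
which we insert in \eqref{fprime}.\qed

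\subsection{The singular expansion}

For $\alpha>0$ and $|\arg z|<\pi$, set
\[\Lambda_\alpha(z)=-\frac{z^\alpha}{\sin\pi\alpha}\ \text{ if }\alpha\notin\mathbb N,\qquad\Lambda_\alpha(z)=\frac{(-1)^{\alpha+1}}\pi\,z^\alpha\log z\ \text{ if }\alpha\in\mathbb N.\]

\begin{pro}\label{sing}
Let $j$ and $\theta$ be as in Lemma \ref{coord}. Let $\alpha=\pi/\theta$, let $\alpha<\beta<\lfloor\alpha\rfloor+1$, and let $m_0>0$ be the value of $m$ at $(\theta,0)$. As a function of $(\eta,q)$, $\sigma\Phi(\sigma,p)$ extends holomorphically to the complex pairs close to $(\theta,0)$ such that $q\neq0$ and $|\arg q|<\pi$. There, we have
\[\sigma\Phi=\Psi(\eta,q)+2^{1-j}\Big(\frac\alpha{m_0}\Big)^3\Lambda_\alpha(q)+O\big(|q|^{\beta-1}(|q|+|\eta-\theta|)\big),\]
where $\Psi$ is holomorphic in a full neighborhood of $(\theta,0)$. If $j=0$ and $\eta\in(\pi/2,\pi)$, then $\Phi\to\Phi_c(\eta)$ when $q\to0$.
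\end{pro}
\proof Consider the even functions
\[h(\xi)=\frac{\xi^2\tanh\frac{\eta\xi}2+2\sigma m\,\xi(\cosh\eta\xi-1)}{\sinh\pi\xi},\qquad
h^*(\xi)=\frac{-\xi^2\coth\frac{\eta\xi}2+2\sigma m\,\xi(\cosh\eta\xi+1)}{\sinh\pi\xi}.\]
They are regular at $0$, and $h(0)=0$. The $k$th term of the sum in \eqref{formula} is $h(\xi_k)$ if $jk$ is even, and $h^*(\xi_k)$ if $jk$ is odd. Set $\ell=-\log q$ and
\[I=\frac\pi\ell\sum_{n\in\mathbb Z}h\Big(\frac{2n\pi}\ell\Big),\qquad I^*=\frac\pi\ell\sum_{n\in\mathbb Z}h^*\Big(\frac{(2n+1)\pi}\ell\Big).\]
For real $\eta$ and small $q>0$, Proposition \ref{exact} says that
\begin{equation}\label{II}
\sigma\Phi=\frac I{2m^3}\ \text{ if }j=0,\qquad\sigma\Phi=\frac{I+I^*}{4m^3}\ \text{ if }j=1.
\end{equation}

For $b>0$, let $\Gamma_b$ be the contour $v\mapsto v+i(b+|v|)$, $v\in\mathbb R$. By the Poisson summation formula, $I=\int_0^\infty h+\sum_{n\geq1}\int_{\mathbb R}h(\xi)e^{in\ell\xi}d\xi$. The same holds for $I^*$, with $h^*$ and a factor $(-1)^n$. The poles of $h$ and $h^*$ are imaginary and have modulus at least $1$. We may therefore move the integrals to $\Gamma_{1/2}$ and sum over $n$:
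\begin{equation}\label{poisson}
I=\int_0^\infty h+\int_{\Gamma_{1/2}}\frac{h(\xi)\,d\xi}{q^{i\xi}-1},\qquad I^*=\int_0^\infty h^*-\int_{\Gamma_{1/2}}\frac{h^*(\xi)\,d\xi}{q^{i\xi}+1}.
\end{equation}

Now let $(\eta,q)$ be complex and close to $(\theta,0)$. On $\mathbb R$, $\Gamma_{1/2}$ and $\Gamma_\beta$, the functions $h$ and $h^*$ are holomorphic in $(\eta,q)$, and they decay exponentially in $|\xi|$, uniformly in $(\eta,q)$, because $\theta<\pi$. If $|\arg q|<\pi$ and $|q|\leq e^{-\pi}$, we have on $\Gamma_b$
\[|q^{-i\xi}|\leq|q|^{b+|v|}e^{\pi|v|}\leq|q|^b.\]
Hence \eqref{poisson} provides the extension. We then move the contour to $\Gamma_\beta$, where the integrals are $O(|q|^\beta)$. The poles that are crossed are the points $ik$, for the integers $1\leq k\leq\alpha$, and the pole $i\pi/\eta$ of $h$.

The pole $ik$ is simple and contributes $q^k/(1\mp q^k)$ times a holomorphic function of $(\eta,q)$, except for $h$ when $k=\alpha$. These terms go into $\Psi$, together with the integrals over $(0,\infty)$. What is left is the integral of $h(\xi)/(q^{i\xi}-1)$ over a fixed circle with center $i\alpha$ and small radius $\delta$. We take $\delta$ such that $\alpha-\delta\geq\max(1,\beta-1)$. On this circle, $q^{-i\xi}=O(|q|^{\alpha-\delta})$. Writing $h_0$ for the function $h$ at $(\eta,q)=(\theta,0)$, this integral is therefore
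\[\oint h_0(\xi)q^{-i\xi}d\xi+O\big(|q|^{\beta-1}(|q|+|\eta-\theta|)\big).\]
Near $i\alpha$, the numerator of $h_0$ is equivalent to $-2\alpha^2/(\theta(\xi-i\alpha))$. The last integral thus equals $4\alpha^3\Lambda_\alpha(q)$, plus a multiple of $q^\alpha$ when $\alpha$ is an integer, and this extra term goes into $\Psi$. With \eqref{II}, the expansion is proved.

For $j=0$ and $q\to0$, we have $\Phi\to(2\sigma m^3)^{-1}\int_0^\infty h$, where $\sigma$ and $m$ take their values at $q=0$. Differentiating the classical identity $\int_0^\infty\frac{\sinh\eta\xi}{\sinh\pi\xi}d\xi=\frac12\tan\frac\eta2$, we find
\[\int_0^\infty\frac{\xi(\cosh\eta\xi-1)}{\sinh\pi\xi}\,d\xi=\frac14\tan^2\frac\eta2=m^2.\]
Since $2\sigma m=-\cot\eta$, the limit is $\Phi_c(\eta)$.\qed

\section{Asymptotics and proofs of the theorems}

We will use the transfer theorem of Flajolet and Odlyzko in the following form, see \cite[Sections VI.2 and VI.3]{FS}.

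\begin{pro}\label{FO}
Let $f$ be $\Delta$-analytic at $r$. Assume that, when $z=1-t/r\to0$ in the corresponding domain, $f(t)=P(z)+c\,\Lambda_\alpha(z)+o(|z|^\alpha)$, where $P$ is a polynomial, $\alpha>0$ and $c\neq0$. Then
\[[t^n]f(t)\sim\frac{c\,\Gamma(1+\alpha)}\pi\,r^{-n}\,n^{-1-\alpha}.\]
\end{pro}

By compactness, a function holomorphic in $|t|<r$ is $\Delta$-analytic at $r$ as soon as it can be continued near every point $t\neq r$ of the circle $|t|=r$, and also to a small sector $|\arg(1-t/r)|<3\pi/4$.

\subsection{Proof of Theorem \ref{loops}}

\subsubsection*{Case $a\notin\{-1/2,1\}$}

Take $j=0$ if $a>-1/2$ and $j=1$ otherwise. Write $\rho=\rho(a)$, $\theta=\theta(a)$ and $z=1-u/\rho$. By \eqref{Qop} and \eqref{Phiop}, for $0<u<\rho$,
\[Q(a,u)=\frac{\sigma\,\Phi(\sigma,p)}{\sqrt u},\qquad\sigma=(1-a)\sqrt u,\quad p=a+2\sigma^2.\]
Let $\sigma_0$ be the value of $\sigma$ at $u=\rho$.\\
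$\bullet$ If $j=0$, then $\sigma_0=1-\sqrt{(1+a)/2}=-\cos\theta/(1-\cos\theta)$, and
\[\eps=2(1-\sigma)^2-1-a=2\sigma_0(1-\sigma_0)z+O(z^2).\]
$\bullet$ If $j=1$, then $\sigma_0=\sqrt{-a/2}=1/(2\sin(\theta/2))$, and $\eps=-az$.

In both cases, Lemma \ref{coord} shows that $\eta$ and $q$ are holomorphic functions of $z$ near $0$, real for real $z$, and that $\eta=\theta+O(z)$ and $q=q_1z+O(z^2)$ with $q_1>0$. Proposition \ref{sing} then extends $Q(a,\cdot)$ to a small sector $|\arg z|<3\pi/4$, in which
\[Q(a,u)=P(z)+\frac{2^{1-j}\alpha^3q_1^\alpha}{m_0^3\sqrt\rho}\,\Lambda_\alpha(z)+O(|z|^\beta)\]
for some polynomial $P$. By Lemma \ref{disc}, $Q(a,\cdot)$ is $\Delta$-analytic at $\rho$, and Proposition \ref{FO} gives the equivalent of $Q_n(a)$. The derivative converges at $\rho$ because $\alpha>1$.

\subsubsection*{Case $a=1$}

A loop is a shuffle of two Bernoulli excursions. Denoting by $C_n$ the Catalan numbers, we have the classical formula $Q_n(1)=\sum_k\binom{2n}{2k}C_kC_{n-k}=C_nC_{n+1}\sim\frac4\pi16^nn^{-3}$. This agrees with $\rho(1)=1/16$ and $\theta(1)=\pi/2$.

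\subsubsection*{Case $a=-1/2$}

By Lemma \ref{disc}, we only have to show that $\rho=1/9$ is a singularity. For $\lambda>3$, set $M_\lambda=\lambda-A+\frac3{2\lambda}B$ and $\phi_\lambda=M_\lambda^{-1}{\bf 1}$. By \eqref{Qop}, $\lambda^{-1}Q(a,\lambda^{-2})=\langle\phi_\lambda,{\bf 1}\rangle$. Since $\|B\|\leq2$, the derivative of this function is
\[-\Big\langle\Big(1-\frac3{2\lambda^2}B\Big)\phi_\lambda,\phi_\lambda\Big\rangle\leq-\frac23\|\phi_\lambda\|^2.\]
If $Q(a,\cdot)$ were regular at $1/9$, then $\phi_\lambda$ would stay bounded as $\lambda\to3$. A weak limit point $\phi\in{\cal H}$ would satisfy
\[M_3\phi=2(1-J^*/2)(1-J/2)\phi={\bf 1}.\]
The contraction $J/2$ has no non-zero fixed vector, and so neither has its adjoint. Thus $1-J^*/2$ is injective. It sends ${\bf 1}$ to ${\bf 1}$, so that $2\phi=1/(1-(x+y)/2)$. But the squares of the coefficients of this series add up to $\sum_n4^{-n}\binom{2n}n=+\infty$, a contradiction.\qed

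\subsection{Proof of Theorem \ref{stacks}}

Take $a=1/S-1$ and $s=\sqrt t\,S/(2S-1)$ in Proposition \ref{trade}. Then $\sigma=\sqrt t$, and \eqref{abm1} becomes $S=\Phi(\sqrt t,1/S-1+2t)$ for small $t$. In other words, $b=1/S(\sigma^2)$ solves
\begin{equation}\label{impl}
G(\sigma,b)=1,\qquad\text{where }G(\sigma,b)=b\,\Phi(\sigma,\,b-1+2\sigma^2).
\end{equation}
We use the parametrization with $j=0$, for which $\eps=2(1-\sigma)^2-b$.

\subsubsection*{The real axis}

The map $\theta\mapsto\sigma=-\cos\theta/(1-\cos\theta)$ is an increasing diffeomorphism from $(\pi/2,\pi)$ onto $(0,1/2)$. Set
\[H(\sigma)=2(1-\sigma)^2\,\Phi_c(\theta)=\frac{\Phi_c(\theta)}{2\sin^4(\theta/2)}.\]
The integral in \eqref{phic}, divided by $\theta$, is decreasing, by concavity of $\tanh$. The logarithmic derivative of $-\theta\tan\theta$ is $1/\theta+2/\sin2\theta<0$, and $\cot^2(\theta/2)$ is decreasing. It follows that $H'<0$. Since $H$ goes from $+\infty$ to $1/2$, the equation $H=1$ has a unique solution $\sigma_*$. This defines $\theta_*$, and $t_*:=\sigma_*^2$ is equal to $1/\mu$.

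Let $0<\sigma<1/2$. By Lemma \ref{def}, $\partial_bG>0$ for $0<b<2(1-\sigma)^2$. By Proposition \ref{sing}, $G(\sigma,b)$ goes from $0$ to $H(\sigma)$ on this interval. For $\sigma<\sigma_*$, equation \eqref{impl} therefore has a unique solution $b(\sigma)$ in it, and this solution is real analytic in $\sigma$. For small $\sigma$ it is $1/S(\sigma^2)$. Thus $S$ can be continued along $[0,t_*)$. By Pringsheim's theorem its radius is at least $t_*$, and $S(t)=1/b(\sqrt t)$ on $(0,t_*)$.

\subsubsection*{A neighborhood of $t_*$}

Here $\alpha=\pi/\theta_*$ belongs to $(1,2)$. Fix $\beta\in(\alpha,2)$ and set $z=1-\sigma^2/t_*$. By Lemma \ref{coord}, $(z,\eps)$ is a system of holomorphic coordinates near $(\eta,q)=(\theta_*,0)$, and $q/\eps$ is holomorphic, with a positive value at the origin. By Proposition \ref{sing}, $G$ extends holomorphically to the small pairs $(z,\eps)$ such that $\eps\neq0$ and $|\arg\eps|<7\pi/8$, and
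\begin{equation}\label{Gexp}
G-1=c_1z-c_2\eps+c_3\eps^\alpha+O\big((|z|+|\eps|)^\beta\big).
\end{equation}
The three constants are positive. Indeed, $c_1=-\sigma_*H'(\sigma_*)/2$, and $c_3>0$ because $\sin\pi\alpha<0$. For $z=0$ and $\eps>0$, Lemma \ref{def} gives $\Phi\leq\Phi_c(\theta_*)$, that is, $G-1\leq-\eps\,\Phi_c(\theta_*)$. Hence $c_2>0$.

Set $e_1=c_1/c_2$, and let $z\neq0$ be small with $|\arg z|<3\pi/4$. The disc $|\eps-e_1z|\leq e_1|z|/4$ is contained in $|\arg\eps|<7\pi/8$. By \eqref{Gexp} and Rouch\'e's theorem, $G-1$ has exactly one zero $\eps(z)$ in this disc. This zero is holomorphic in $z$. For $z>0$ it is real, by conjugation, and then positive. By the uniqueness of $b(\sigma)$, we have for these values
\[S(t)=\frac1{2(1-\sqrt t)^2-\eps(z)},\qquad t=t_*(1-z),\]
and this formula continues $S$ to the sector. Equation \eqref{Gexp} gives first $\eps(z)=e_1z+O(|z|^\alpha)$, which is \eqref{trans}. It then gives $\eps(z)=e_1z+e_2z^\alpha+o(|z|^\alpha)$, with $e_2=c_3e_1^\alpha/c_2$. Consequently, for some real number $S_1$,
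\begin{equation}\label{Sexp}
S(t)=S(t_*)+S_1z+e_2S(t_*)^2z^\alpha+o(|z|^\alpha).
\end{equation}
In particular, the radius of $S$ is $t_*$, and the series converges on the closed disc $|t|\leq t_*$.

\subsubsection*{The other points of the circle}

Set $Y=S-1$ and $Y_*=Y(t_*)$. Equation \eqref{abm2} reads $Y(t)=U(t,Y(t))$, where
\[U(t,y)=\sum_{n\geq1}\sum_{k=0}^{2n}c_{n,k}\,t^n\,y^k(1+y)^{2n-k}\]
has non-negative coefficients and $U(t_*,Y_*)=Y_*<+\infty$. On $(0,t_*)$ we have $(1-\partial_yU)Y'=\partial_tU>0$. By monotone convergence, $\partial_yU(t_*,Y_*)\leq1$.

Let $|t_0|=t_*$ with $t_0\neq t_*$. Since $Y=t+2t^2+\cdots$, we can choose $y_1$ such that $|Y(t_0)|<y_1<Y_*$. The number $\nu=(1+y_1)/(1+Y_*)$ satisfies $y_1/Y_*\leq\nu<1$, whence
\[y_1^k(1+y_1)^{2n-k}\leq\nu^{2n}\,Y_*^k(1+Y_*)^{2n-k}.\]
So $U$ converges for $|t|\leq t_*/\nu^2$ and $|y|\leq y_1$, and is holomorphic near $(t_0,Y(t_0))$. Moreover
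\[|\partial_yU(t_0,Y(t_0))|\leq\partial_yU(t_*,y_1)<\partial_yU(t_*,Y_*)\leq1,\]
where the strict inequality comes from the term $t(1+y)^2$ of $U$. As $Y$ is continuous on the closed disc, the implicit function theorem continues it to a neighborhood of $t_0$.

Hence $S$ is $\Delta$-analytic at $t_*$. Since $z^\alpha$ is a positive multiple of $\Lambda_\alpha(z)$, formula \eqref{Sexp} and Proposition \ref{FO} give $s_n\sim\kappa\mu^nn^{-1-\alpha}$ with $\kappa>0$.\qed

\begin{comm}
In \cite{ABM}, the conjectured positivity in $a+1$ serves to make the implicit equation \eqref{abm1} monotone. Once corners are traded for peaks, the monotonicity that is needed is given by Lemma \ref{def}. This is why the third conjecture of \cite{ABM} can be left aside.
\end{comm}

\small
\begin{thebibliography}{99}

\bibitem{AAL} M. Albert, M. Atkinson, S. Linton, \emph{Permutations generated by stacks and deques}, Ann. Comb. 14 (2010), 3--16.

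\bibitem{ABM} M. Albert, M. Bousquet-M\'elou, \emph{Permutations sortable by two stacks in parallel and quarter plane walks}, European J. Combin. 43 (2015), 131--164.

\bibitem{DW} D. Denisov, V. Wachtel, \emph{Random walks in cones}, Ann. Probab. 43 (2015), 992--1044.

\bibitem{EP} A. Elvey Price, \emph{Permutations sortable by deques and two stacks in parallel share the same growth rate}, preprint (2019).

\bibitem{EPG} A. Elvey Price, A. J. Guttmann, \emph{Permutations sortable by deques and by two stacks in parallel}, European J. Combin. 59 (2017), 71--95.

\bibitem{ENR} A. Elvey Price, A. Nessmann, K. Raschel, \emph{Logarithmic terms in discrete heat kernel expansions in the quadrant}, preprint (2023).

\bibitem{EI} S. Even, A. Itai, \emph{Queues, stacks and graphs}, in Theory of Machines and Computations, Academic Press (1971), 71--86.

\bibitem{FIM} G. Fayolle, R. Iasnogorodski, V. Malyshev, \emph{Random walks in the quarter-plane}, Springer (1999).

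\bibitem{FS} P. Flajolet, R. Sedgewick, \emph{Analytic combinatorics}, Cambridge University Press (2009).

\bibitem{KNU} D. E. Knuth, \emph{The art of computer programming, Vol. 1}, Addison-Wesley (1968).

\bibitem{LM} J.-M. Labarbe, J.-F. Marckert, \emph{Asymptotics of Bernoulli random walks, bridges, excursions and meanders with a given number of peaks}, Electron. J. Probab. 12 (2007), 229--261.

\bibitem{PRA} V. R. Pratt, \emph{Computing permutations with double-ended queues, parallel stacks and parallel queues}, Proc. 5th ACM Symposium on Theory of Computing (1973), 268--277.

\bibitem{RAS} K. Raschel, \emph{Counting walks in a quadrant: a unified approach via boundary value problems}, J. Eur. Math. Soc. 14 (2012), 749--777.

\bibitem{TAR} R. Tarjan, \emph{Sorting using networks of queues and stacks}, J. ACM 19 (1972), 341--346.

\bibitem{WW} E. T. Whittaker, G. N. Watson, \emph{A course of modern analysis}, 4th edition, Cambridge University Press (1927).

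\end{thebibliography}

\end{document}
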